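\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wick}[1]{{:}#1{:}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{hyp}[theo]{Assumption}

\begin{document}

\title[Weak error expansions in dimension three]{Weak error expansions of splitting schemes for the three-dimensional stochastic Allen-Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


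\begin{abstract}
We analyze the weak error of a fully discrete splitting scheme for the renormalized stochastic Allen-Cahn equation with space-time white noise on the three-dimensional torus, that is, for the dynamical $\Phi^4_3$ model. We prove that the weak order is $\frac12$ with respect to the time step, that this order cannot be improved, and that the error has an asymptotic expansion to all orders in the quantities $\Delta t^{j/2}(\log\Delta t)^l$. Richardson extrapolation therefore gives approximations of arbitrarily high weak order for this singular SPDE.

The expansion holds in total variation, for the joint law of finitely many observations at arbitrary times. It requires neither a small coupling constant nor a gradient structure. The proof combines a perturbative expansion at small scales with a time-shifted Girsanov transformation at large scales.
\end{abstract}

\maketitle

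\section{Introduction}\label{sec:intro}

This article is concerned with the approximation in distribution of the stochastic Allen-Cahn equation
\begin{equation}\label{eq:AC}
\partial_tX=\Delta X+\infty\cdot X-X^3+\dot W,\qquad t\ge0,\ x\in\T^3=(\R/\Z)^3,
\end{equation}
where $\dot W$ is Gaussian space-time white noise. The equation describes a two-phase system subject to thermal fluctuations, in the physical dimension. Its solution is a distribution of regularity below $-\frac12$, and the cubic term has to be compensated by an infinite linear term. Local solutions were constructed in~\cite{Hairer,CC,Kupiainen}, and they are global by~\cite{MW}.

\medskip

Our objective is to describe the weak error of the linear implicit splitting scheme of Br\'ehier and Gouden\`ege~\cite{BG1,BG2}, when it is applied to~\eqref{eq:AC}. On a grid of mesh size $\eps$, with time step $\Delta t=\kappa\eps^2$, the scheme reads
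\begin{equation}\label{eq:scheme}
X_{n+1}=(I-\Delta tA_\eps)^{-1}\Bigl(\Phi_{\Delta t}(X_n)+W^\eps((n+1)\Delta t)-W^\eps(n\Delta t)\Bigr).
\end{equation}
Here $A_\eps$ is the finite difference Laplacian, and $\Phi$ is the explicit flow of $\dot y=m_\eps y-y^3$. The diverging constant $m_\eps$ is given in~\eqref{eq:mass}.

In dimension one, where no renormalization is needed, the weak order $\frac12$ was proved in~\cite{BG2}, extending the result of~\cite{Debussche} beyond globally Lipschitz nonlinearities. Other discretizations were then treated, see for instance~\cite{CH,CGW}. Schemes which sample the stochastic convolution are now known to have higher orders~\cite{DGK,AGK}. In dimension two, a strong rate for the Galerkin approximation is given in~\cite{MZ}. In dimension three, lattice approximations with continuous time converge in probability~\cite{HM,ZZ}, but we know of no published weak rate.

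For stochastic differential equations much more is available than a rate. The weak error can be expanded in powers of the time step~\cite{TT}, even for measurable test functions~\cite{BT}, and this is what justifies extrapolation. In field theory, Symanzik~\cite{Symanzik} predicted that lattice errors have expansions in powers of the mesh size and of its logarithm; see~\cite{Keller} for a result at the level of formal power series.

\medskip

Our main result, Theorem~\ref{th:main}, gives such an expansion for the dynamics~\eqref{eq:AC}. Let $Y=(\langle X(T_i),f_i\rangle)_{1\le i\le q}$ be a vector of observations, and let $Y^\eps$ be its numerical counterpart. Then, for every $k$ and every bounded measurable $\varphi$,
\[
\E[\varphi(Y^\eps)]-\E[\varphi(Y)]=\sum_{j=1}^{k}\sum_{l=0}^{l_k}\nu_{j,l}(\varphi)\,\eps^j(\log\eps)^l+O\bigl(\|\varphi\|_\infty\,\eps^{k+\frac12}\bigr).
\]
In particular, the order $\frac12$ of~\cite{BG2} survives in dimension three, and Theorem~\ref{th:sharp} shows that it is attained. By extrapolation, $\E[\varphi(Y)]$ can be computed with accuracy $\mathrm{tol}$ at cost $\mathrm{tol}^{-2-\alpha}$, for any $\alpha>0$. The expansion also holds for systems with a coercive cubic nonlinearity, which need not be reversible.

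We do not use the Kolmogorov equation, on which~\cite{BG2,Debussche} rely. We introduce instead an intermediate scale $\lambda\approx\eps^{1/100}$. Below this scale, finitely many terms of the perturbation series solve the equation up to any prescribed power of $\eps$. The drift above this scale is transferred to the noise by a Girsanov transformation. The Girsanov exponent is large, but it is a sum of small and locally dependent terms, so that its exponential moment can be computed from finitely many cumulants. Since only laws are compared, the remaining defect in the equation can also be absorbed in the noise. No stability estimate is needed.

Several ingredients come from earlier work. Time-shifted Girsanov transformations appear in~\cite{MS,MRS,HKN}, and effective equations at an intermediate scale in~\cite{Kupiainen,Duch}. Expansions of very high order are used to compensate polynomial losses in~\cite{DH}. A maximum principle for a regularized field gives a priori bounds in~\cite{MoW}. Our analysis of diagrams uses the power counting of Weinberg and Hepp, see~\cite{HairerBPHZ}, and an induction modelled on that of Epstein and Glaser~\cite{EG}.

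\medskip

Section~\ref{sec:setting} describes the setting, and Section~\ref{sec:results} contains the statements. The perturbative expansion is studied in Section~\ref{sec:pert}. Theorems~\ref{th:main} and~\ref{th:sharp} are proved in Sections~\ref{sec:proof} and~\ref{sec:sharp}.

\section{Setting}\label{sec:setting}

We fix $\kappa\ge0$; the value $\kappa=0$ stands for continuous time. For $h>0$, let $\Lambda_h=(\kappa h^2\Z)\times(h\Z)^3$, where the first factor is $\R$ if $\kappa=0$. Integrals and inner products over discrete variables are sums weighted by the volume of a cell. For $z=(t,x)$ we set $\|z\|=|t|^{1/2}+|x|$, and dilations are parabolic: $\rho z=(\rho^2t,\rho x)$. We also fix a smooth function $\theta:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{Assumptions}

\subsubsection{Linear operator}

Let $A_h$ be the nearest neighbour Laplacian with mesh size $h$. Let $P_t=(I-\kappa h^2A_h)^{-t/(\kappa h^2)}$, or $P_t=e^{tA_h}$ if $\kappa=0$. For $t>0$ denote by $G^h(t,\cdot)$ the kernel of $P_t$ on $(h\Z)^3$, which is a probability density, and set $G^h=0$ for $t\le0$. Then $G^h(z)=h^{-3}G^1(z/h)\le h^{-3}$, and for every $N$,
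\begin{equation}\label{eq:LLT}
\Big|G^h(z)-\sum_{j<N}h^{2j}G_j(z)\Big|\le C_Nh^{2N}\|z\|^{-3-2N},\qquad z\in\Lambda_h,\ \|z\|\ge h.
\end{equation}
Here $G_0$ is the heat kernel. Each $G_j$ is a linear combination of functions $t^i\partial_x^\alpha G_0$; it is smooth away from the origin and homogeneous of degree $-3-2j$. Inequality~\eqref{eq:LLT} is the classical local Edgeworth expansion, see~\cite[\S22]{BR}. It follows from Taylor's formula and integration by parts in the Fourier representation of $G^1(t,\cdot)$, whose symbol is $(1+\kappa\mathfrak a)^{-t/\kappa}$, or $e^{-t\mathfrak a}$, with $\mathfrak a(\vartheta)=\sum_{i=1}^34\sin^2(\vartheta_i/2)$.

The stationary covariance of the linear equation is
\[
C^h(z)=\int_{\Lambda_h}G^h(z+z')G^h(z')dz'=\int_{s>0}G^h(|t|+2s,x)ds.
\]
By~\eqref{eq:LLT}, $C^1(z)=\frac{1}{8\pi|x|}\operatorname{erf}\bigl(\frac{|x|}{2\sqrt{|t|}}\bigr)+O(\|z\|^{-3})$ at infinity. Consequently $\int G^1(C^1)^2dx=(384\pi^2t)^{-1}+O(t^{-2})$, and we may define
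\begin{equation}\label{eq:constants}
c_1=C^1(0),\qquad c_2=9\kappa c_1^2+18\lim_{\rho\to\infty}\Bigl(\int_{\Lambda_1\cap\{t\le\rho\}}G^1(C^1)^2dz-\frac{\log\rho}{384\pi^2}\Bigr).
\end{equation}

\subsubsection{Wiener process}

The unknown has $d\ge1$ components. The mesh size always satisfies $1/\eps\in\N$. The processes $\eps^{3/2}W^\eps(\cdot,x)$, for $x\in(\eps\Z/\Z)^3$, are independent standard Brownian motions in $\R^d$.

\subsubsection{Nonlinearities}

Let $B_0$ be a $d\times d$ matrix. Let $\cN(y)_i=\sum_{j,l,m}\cN_{ijlm}y_jy_ly_m$, with coefficients symmetric in the last three indices, and assume that
\begin{equation}\label{eq:coercive}
y\cdot\cN(y)>0\qquad\text{for all }y\in\R^d\setminus\{0\}.
\end{equation}
Define $(B_1)_{ij}=\sum_l\cN_{ijll}$, $(B_2)_{in}=\sum_{j,l,m}\cN_{ijlm}\cN_{jlmn}$, and
\begin{equation}\label{eq:mass}
m_\eps=B_0+\frac{3c_1}{\eps}B_1+\Bigl(\frac{3}{32\pi^2}\log\eps-c_2\Bigr)B_2.
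\end{equation}
The Allen-Cahn case is $d=1$, $\cN(y)=\beta y^3$ with $\beta>0$. Then $B_1=\beta$ and $B_2=\beta^2$.

\subsection{Splitting scheme}

Let $x_0\in\mathcal C^\infty(\T^3,\R^d)$, and let $\Phi$ be the flow of $\dot y=m_\eps y-\cN(y)$. If $\kappa>0$, we set $X^\eps(n\Delta t)=X_n$, where $X_n$ is given by~\eqref{eq:scheme} and $X_0$ is the restriction of $x_0$ to the grid. If $\kappa=0$, $X^\eps$ solves
\[
dX^\eps=\bigl(A_\eps X^\eps+m_\eps X^\eps-\cN(X^\eps)\bigr)dt+dW^\eps
\]
with the same initial condition. By~\eqref{eq:coercive}, both are defined for all times.

\subsection{The limit equation}\label{sec:limit}

Consider the Allen-Cahn case with $\kappa=0$. By~\cite[Theorem~1.1]{HM} and the absence of explosion~\cite{MW}, $\langle X^\eps(t),f\rangle$ converges in probability to $\langle X(t),f\rangle$ along dyadic $\eps$, for $t>0$ and smooth $f$, when the noises are suitably coupled. Here $X$ is the dynamical $\Phi^4_3$ model with coupling constant $\beta$. The renormalization constants of~\cite{HM} are defined with a truncated heat kernel. They differ from~\eqref{eq:mass} by a convergent sequence, which only changes the origin of the parameter $B_0$. We use these results only to identify the limit in Theorem~\ref{th:main}.

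\section{Weak convergence results}\label{sec:results}

The observations satisfy the following condition.

\begin{hyp}\label{ass:obs}
The times $0<T_1\le\dots\le T_q=T$ are integer multiples of $\kappa$ if $\kappa>0$. The functions $f_1,\dots,f_q$ belong to $\mathcal C^\infty(\T^3,\R^d)$, and those attached to the same time are linearly independent.
\end{hyp}

Let $\nu^\eps$ be the law on $\R^q$ of $Y^\eps=\bigl(\langle X^\eps(T_i),f_i\rangle\bigr)_{1\le i\le q}$.

\begin{theo}\label{th:main}
Let Assumption~\ref{ass:obs} hold. There exist a probability measure $\nu$, which does not depend on $\kappa$, and finite signed measures $\nu_{j,l}$ on $\R^q$, with the following property. For every $k\ge1$ there exist $l_k\in\N$, depending only on $k$ and $q$, and $C_k\in(0,\infty)$, such that for all $\eps$,
\begin{equation}\label{eq:main}
\Big\|\nu^\eps-\nu-\sum_{j=1}^{k}\sum_{l=0}^{l_k}\eps^j(\log\eps)^l\,\nu_{j,l}\Big\|_{\rm TV}\le C_k\,\eps^{k+\frac12}.
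\end{equation}
In the Allen-Cahn case, $\nu$ is the law of $\bigl(\langle X(T_i),f_i\rangle\bigr)_{1\le i\le q}$.
\end{theo}

\begin{cor}\label{cor:richardson}
Let $\kappa>0$. Then $\|\nu^\eps-\nu\|_{\rm TV}\le C_\alpha\Delta t^\alpha$ for every $\alpha<\frac12$. Moreover, if the weights $w_i$ are defined by $\sum_iw_ix^i=\prod_{j=1}^k\bigl(\frac{x-2^{-j}}{1-2^{-j}}\bigr)^{l_k+1}$, then for every bounded measurable $\varphi$,
\[
\Big|\sum_iw_i\,\E\bigl[\varphi(Y^{\eps/2^i})\bigr]-\int\varphi\,d\nu\Big|\le C_k\|\varphi\|_\infty\Delta t^{\frac k2+\frac14}.
\]
\end{cor}

Indeed, the weights sum to one and annihilate the other terms in~\eqref{eq:main}. With the fast Fourier transform, one trajectory of the Allen-Cahn scheme costs $O(\eps^{-5}|\log\eps|)$ operations. The Monte Carlo method thus reaches the root mean square accuracy $\mathrm{tol}$ at cost $O(\mathrm{tol}^{-2-5/k})$, for any $k$.

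Without extrapolation, the order $\frac12$ is optimal.

\begin{theo}\label{th:sharp}
Consider the Allen-Cahn case with $B_0=0$, $x_0=1$, $q=1$, $f_1=1$ and $\varphi(y)=\sin(y-1)$. For every $\kappa\ge0$, with at most one exception, and every sufficiently small $\beta>0$, there exists $c>0$ such that, for all small $\eps$,
\[
\big|\E[\varphi(Y^\eps)]-\E[\varphi(\langle X(T),1\rangle)]\big|\ge c\,\eps.
\]
\end{theo}

\begin{rem}
We do not compute the measures $\nu_{j,l}$, and the integers $l_k$ given by the proof are far from optimal. When $d\ge2$, the limit law is constructed by the proof, and we do not compare it with a pathwise notion of solution.
\end{rem}

The proof of Theorem~\ref{th:main} never compares the scheme with the limit equation. We fix an intermediate scale $1/L$, and we expand $\nu^\eps$ for those $\eps$ which are comparable to $L^{-100}$, with coefficients depending on $L$. The ranges of $\eps$ associated with $L$ and $2L$ overlap, and this forces the coefficients to converge.

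\section{The perturbative expansion at small scales}\label{sec:pert}

The main results of this section are Propositions~\ref{prop:moments} and~\ref{prop:expansion}. They concern an auxiliary equation, in which the large scales of the drift have been removed.

\subsection{Rescaling and parameters}

Fix $k\ge1$. Let $L$ be a large power of $2$, and let
\begin{equation}\label{eq:window}
L^{100}\le1/\eps\le(4L)^{100}.
\end{equation}
Set
\[
\lambda=1/L,\quad h=L\eps,\quad\tau_i=L^2T_i,\quad\tau=L^2T,\quad M=L^{1/100},\quad R=L^\delta,\quad n_0=1000k.
\]
The number $\delta>0$ is chosen small depending on $k$. An integer $r$ is then chosen large depending on $k$ and $\delta$. Multiplicative constants may depend on $k,\delta,r$ and on the data.

We write $A\prec B$ if $A\le C(R|\log h|)^{C_0}B$, where the exponent $C_0$ depends only on $k$. We choose $\delta$ so that, under~\eqref{eq:window}, all these factors are $o(M^{1/4})$. A quantity is \emph{negligible} if it is $O(\eps^N)$, where $N$ can be made arbitrarily large by the choice of $r$. An event has \emph{overwhelming probability} if its complement has probability $O(\eps^N)$ for every $N$. The two propositions of this section do not use the upper bound in~\eqref{eq:window}.

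The process $\lambda^{1/2}X^\eps(\lambda^2t,\lambda x)$ is defined on $\Lambda_h\cap\{t\ge0\}$, is $L$-periodic in space, and solves
\begin{equation}\label{eq:rescaled}
u=Pu_0+G\bigl(\xi+\Psi^\lambda(u)\bigr),\qquad u_0=\lambda^{1/2}x_0(\lambda\,\cdot).
\end{equation}
Here $\xi$ is a white noise, and $G$ is the convolution with $G^h$, acting on functions which vanish for $t<0$. To define $\Psi^s$, consider the equation
\begin{equation}\label{eq:ODE}
\dot y=-s\,\wick{\cN(y)}+s^2\mu y,\qquad\mu=B_0+\Bigl(\frac{3}{32\pi^2}\log(\lambda h)-c_2\Bigr)B_2.
\end{equation}
The colons denote Wick ordering with variance $c_1/h$, so that $\wick{\cN(y)}=\cN(y)-3c_1h^{-1}B_1y$. Then $y+\kappa h^2\Psi^s(y)$ is the solution at time $\kappa h^2$ starting from $y$. If $\kappa=0$, $\Psi^s$ is the vector field in~\eqref{eq:ODE}.

Expanding in $s$ with $\mu$ fixed, and using the variables $h^{1/2}y$ and $hs$, we get
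\begin{equation}\label{eq:vertices}
\Psi^s(y)=\sum_{n\ge1}s^n\sum_{p\le2n+1,\ p\text{ odd}}h^{\omega(n,p)}\,\wick{\alpha_{n,p}(y)},\qquad\omega(n,p)=n+\frac{p-5}{2}.
\end{equation}
Each $\alpha_{n,p}$ is a homogeneous polynomial map of degree $p$, whose coefficients are polynomials in $\mu$. We have
\begin{equation}\label{eq:alpha}
\alpha_{1,3}=-\cN,\qquad\alpha_{1,1}=0,\qquad\alpha_{2,1}=\mu+9\kappa c_1^2B_2.
\end{equation}
The last term is the double contraction in $\frac{\kappa h^2}{2}\wick{\cN'(y)}\,\wick{\cN(y)}$.

\subsection{Decomposition of the noise}

Let $e$ be a Daubechies scaling function~\cite{Daubechies} of class $\mathcal C^r$, supported in $[0,D]$ with $D\in\N$, whose integer translates are orthonormal and reproduce the polynomials of degree less than $r$. In each space variable we use the $L$-periodized translates of $e$. In time we use $e(\cdot-i)$ for $0\le i\le2\tau$, together with a basis of the span of the restrictions to $[0,\infty)$ of $e(\cdot-i)$, $-D<i<0$, as in~\cite{Meyer}. This last basis is obtained from a fixed one by Gram-Schmidt orthonormalization for the lattice inner product. By the Euler-Maclaurin formula, its coefficients have expansions in powers of $h$.

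Take the tensor products of these functions and of the canonical basis of $\R^d$. By Poisson summation, their Gram matrix on the lattice is $I+O(h^r)$, and it is banded. Multiply them by $1-h^{r-1}$, and denote the result by $(e_a)$. There are $O(L^5)$ indices $a$, and
\[
\Pi f=\sum_a\langle f,e_a\rangle e_a\qquad\text{satisfies}\qquad0\le\Pi\le1.
\]
The time support of $e_a$ is contained in $[t_a,t_a+D]$, for an integer $t_a\ge0$. We identify a vector $(\eta_a)$ with the function $\eta=\sum_a\eta_ae_a$.

Let the $\zeta_a$ be independent standard Gaussian variables. Let $\xi'$ be an independent centered Gaussian field with covariance $1-\Pi$. Then
\[
\xi=\zeta+\xi'
\]
is a white noise, and $\xi'$ has a bounded range of dependence.

We also need a version of $\Pi$ with a time delay. For $t\ge0$, let
\[
\psi_a(t,x)=\sum_{j=1}^r(-1)^{j+1}\binom rje_a(t+4jD,x),\qquad Qf=\sum_a\langle f,\psi_a\rangle e_a.
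\]
The function $\psi_a$ is supported in $\{t\le t_a-3D\}$. Since $\sum_{j=1}^r(-1)^{j+1}\binom rjg(t+4jD)=g(t)$ for polynomials $g$ of degree less than $r$, both $\Pi$ and the adjoint $Q^*$ reproduce these polynomials locally, up to $O(h^{r-1})$. Taylor's formula then gives, for $z=(t,x)$ with $0\le t\le\tau$,
\begin{equation}\label{eq:reproduction}
|(1-\Pi)g(z)|+|(1-Q^*)g(z)|\le CR^{-r},
\end{equation}
whenever $|\partial^\alpha g|\le R^{-|\alpha|}$ for $|\alpha|\le r$ in a sufficiently large bounded neighbourhood of $z$.

\subsection{The auxiliary equation}

Define the kernels
\[
K=G^h\,\theta(t/R^2)\,\theta(|x|/R^2),\qquad G_>=G^h\,\bigl(1-\theta(t/R^2)\bigr).
\]
By~\eqref{eq:LLT}, the periodization of $G^h-K-G_>$ is negligible. For a deterministic vector $\eta$, set
\[
\bar u=Pu_0+G_>\eta,\qquad b=\bar u+K\eta,\qquad U_0=b+K\xi',
\]
and consider the equation
\begin{equation}\label{eq:aux}
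F=\one_{t<\tau}\Psi^s\bigl(U_0+K(1-Q)F\bigr).
\end{equation}
As $\Psi^0=0$, it has a unique formal power series solution $\sum_{n\ge1}s^nF_n$. Let $U_n=K(1-Q)F_n$ for $n\ge1$. From now on,
\[
F=\sum_{n=1}^{n_0}\lambda^nF_n,\qquad Z_a=\langle F,\psi_a\rangle.
\]
Note that $F_n(z)$ is a polynomial of degree at most $2n+1$ in $U_0$. It only involves values of $U_0$ at times not later than $t$, within Euclidean distance $CR^2$ of $z$.

We write $\E_0$ for the expectation over $\xi'$ with $\eta$ frozen, and $\|\cdot\|_p$ for the associated norms.

\begin{propo}\label{prop:moments}
Let $U_0=b+K\xi'$, where $b$ is any deterministic function such that $|b|\le4M$ up to a time $t_*$. Let $z$ be a point before $t_*$. Let $\psi$ be bounded, and supported before $t_*$ in a box of bounded size. Then, for $1\le n\le n_0$ and all $p<\infty$,
\begin{gather*}
\|K\xi'(z)\|_p\prec h^{-1/2},\qquad\|U_n(z)\|_p+\|\langle F_n,\psi\rangle\|_p\prec M^{2n+1},\\
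\|\langle F_1+\one_{t<\tau}\cN(b),\psi\rangle\|_p\prec M^2.
\end{gather*}
\end{propo}

Let $\bar u_0$ be the limit of $\bar u$ as $h\to0$, obtained by using the heat kernel and continuous integrals. The set
\[
\cG=\Bigl\{\eta:\ \max_a|\eta_a|\le2R,\ \sup_{t\le\tau}|\bar u_0|\le2M\Bigr\}
\]
depends neither on $h$ nor on $\kappa$.

A test function is called \emph{regular} if it is supported in a box of bounded size and has the form $\one_{t<\tau_i}\bigl(\sum_{j<r-1}h^j\psi^{(j)}+O(h^{r-1})\bigr)$, where the $\psi^{(j)}$ are bounded in $\mathcal C^r$ and $\psi^{(0)}$ is independent of $\kappa$.

\begin{propo}\label{prop:expansion}
Let $\eta\in\cG$. Consider a product of at most $2n_0$ variables of the form $\langle\xi',\psi\rangle$ or $\langle F_{n_i},\psi\rangle$, with $n_i\le n_0$. Assume that the test functions are regular and lie within distance $CR^2$ of each other. Let $n=\sum n_i$, and let $I_h$ be the $\E_0$-expectation of the product. Then
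\begin{equation}\label{eq:local}
\Big|I_h-I_{0,0}-\sum_{j=1}^{2k}\sum_{l\le C_0}h^j(\log h)^lI_{j,l}\Big|\prec M^{3n}h^{2k+\frac12},\qquad|I_{j,l}|\prec M^{3n}.
\end{equation}
The coefficients do not depend on $h$, and $I_{0,0}$ does not depend on $\kappa$.
\end{propo}

\subsection{Proof of Proposition~\ref{prop:moments}}\label{sec:power}

The bound on $K\xi'$ follows from $\int K^2\le c_1/h$. For the other bounds, by Gaussian hypercontractivity, it suffices to consider $p=2$.

\subsubsection*{Diagrams}

By~\eqref{eq:vertices} and~\eqref{eq:aux}, $F_n$ is a finite sum over rooted trees. A vertex $v$ has a position $z_v$, an order $n_v$ and $p_v$ ordered slots, and it carries the factor $h^{\omega(n_v,p_v)}\alpha_{n_v,p_v}$. The orders sum to $n$. A slot is either joined to a child by the kernel $J$ of $K(1-Q)$, or occupied by $U_0$. There are at most $2n+1$ occupied slots, and those of a given vertex are Wick ordered.

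By Wick's theorem, a moment is a finite sum of diagrams. A diagram is a forest in which each occupied slot either receives the factor $b$ or is paired with another one. A pair on distinct vertices gives the covariance $\sC(z_v,z_w)$ of $K\xi'$. A pair on a single vertex, called a loop, gives $\sC(z_v,z_v)-c_1/h$. All vertices lie in a box of side $CR^2$, and~\eqref{eq:LLT} gives
\begin{equation}\label{eq:kernels}
\begin{gathered}
|J(z,z')|\prec(\|z-z'\|+h)^{-3},\qquad|\sC(z,z')|\prec(\|z-z'\|+h)^{-1},\\
|\sC(z,z)-c_1/h|\prec1+(\sqrt t+h)^{-1}.
\end{gathered}
\end{equation}

For a nonempty set $B$ of vertices, let $N_J$ and $N_{\sC}$ be the numbers of edges of each type which join two distinct vertices of $B$. Let $n(B)=\sum_Bn_v$, $i(B)=|B|-N_J$ and $m(B)=\sum_Bp_v-N_J-2N_{\sC}$. Define
\begin{equation}\label{eq:degree}
\omega(B)=\sum_{v\in B}\omega(n_v,p_v)+5(|B|-1)-3N_J-N_{\sC}=n(B)+\frac{5i(B)+m(B)}{2}-5.
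\end{equation}
We have $m(B)\ge0$, and $i(B)\ge1$ since the $J$-edges form a forest. The sum $i(B)+m(B)$ is even, since each $p_v$ is odd. Hence $\omega(B)$ is an integer, and $\omega(B)\ge n(B)-2$. Together with $\omega(1,3)=0$, this shows that $\omega(B)\ge0$ for all $B$.

If $|B|\ge2$, equality requires $n(B)=2$ and $i(B)=m(B)=1$. Then $B$ consists of two vertices of type $(1,3)$, joined by one $J$-edge and two $\sC$-edges. Such a pair is called a \emph{sunset}.

\subsubsection*{Diagrams without loops}

For a dyadic scale $\rho\in[h,1]$, call clusters the connected components of the relation $\|z_v-z_w\|\le\rho$. Choose a rooted spanning tree on the vertices which connects each cluster by edges of length at most its scale. There are at most $C|\log h|^{C_0}$ possibilities for the nested family of clusters and the spanning tree; we fix one.

Let $\rho_{vw}$ be the first scale at which $v$ and $w$ belong to the same cluster, or $1$ if there is none. Then $\|z_v-z_w\|+h\ge\rho_{vw}/2$. We bound the kernels by~\eqref{eq:kernels}, and integrate the positions starting from the leaves of the spanning tree. Each of its edges $vw$ gives a volume $\prec\rho_{vw}^5$. Write each power of $h$ or of $\rho_{vw}$ as a product over the larger dyadic scales. Leaving aside the factors $b$, the integral of the absolute value of the integrand is
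\begin{equation}\label{eq:Hepp}
\prec\prod_{\rho}\ \prod_{B\text{ cluster at scale }\rho}2^{-\omega(B)}\le1.
\end{equation}

\subsubsection*{Loops}

At a vertex of order at least two, we bound a loop by $h^{-1}$. This amounts to lowering $p_v$ by two, and $\omega(n_v,p_v)$ remains nonnegative.

At a vertex of type $(1,3)$, we keep the weight $1+t^{-1/2}$. Its integral over a ball of radius $\rho\le1$ is at most $C\rho^4$, instead of $C\rho^5$ (on the lattice, $\sqrt t$ is replaced by $\sqrt t+h$). This loss only affects scales at which the vertex is not alone in its cluster. At these scales it amounts to giving the vertex the type $(1,1)$. Such a cluster has $n(B)\ge2$, so that $\omega(B)\ge0$ still holds. At the root of the spanning tree the weight is integrable. Thus~\eqref{eq:Hepp} remains valid.

\subsubsection*{Conclusion}

Each factor $b$ costs $4M$, which gives the bound on $\langle F_n,\psi\rangle$. Adding $\cN(b)$ to $F_1$ removes the only term with three such factors.

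For $\E_0|U_n(z)|^2$, add a fixed vertex at $z$, joined to the roots of the two trees by $J$-edges, and take it as the root of the spanning tree. Consider a cluster made of this vertex and of a nonempty set $B$ containing $j\le2$ of the two roots. Since $i(B)\ge j$, its exponent is $\omega(B)+5-3j\ge n(B)-j/2\ge0$. The same bound follows. \qed

\subsection{Proof of Proposition~\ref{prop:expansion}}

A family $(S_h)_{0<h\le1}$ of distributions is called \emph{expandable} if there exist distributions $S_{j,l}$, indexed by integers $j$ bounded below and by finitely many $l\ge0$ for each $j$, with the following property. For every $N$ and every compact set, there exist $m$ and $C$ such that, for all $\Theta$ supported in this set,
\[
\Big|S_h(\Theta)-\sum_{j\le N}\sum_lh^j(\log h)^lS_{j,l}(\Theta)\Big|\le Ch^{N+\frac12}\|\Theta\|_{\mathcal C^m}.
\]
The proof of the next result is postponed to Section~\ref{sec:lattice}.

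\begin{lemma}\label{lem:lattice}
Consider a finite oriented graph without loops, where multiple edges are allowed. For each vertex $v$, let $H_v$ be one of $\R$, $[0,\infty)$ and $(-\infty,0)$. Then
\[
S_h(\Theta)=\int\Theta\bigl((z_v)_v\bigr)\prod_v\one_{H_v}(t_v)\prod_{\text{\rm edges }(v,w)}G^h(z_v-z_w)\prod_vdz_v,\qquad z_v\in\Lambda_h,
\]
is expandable. The bounds are uniform under a common translation of the vertices in space, and also in time if $H_v=\R$ for all $v$.
\end{lemma}

We first obtain an expansion of $I_h$ which may contain divergent terms. We then show that these terms vanish.

\subsubsection*{Expansion of $\bar u$}

Let $N$ and $m$ be given, and let $r$ be large. We claim that, for $t\le\tau$,
\begin{equation}\label{eq:ubar}
\bar u=\sum_{j<N}h^j\bar u_j+O(L^6h^N),\qquad\|\bar u_0\|_{\mathcal C^m}\prec M,\qquad\|\bar u_j\|_{\mathcal C^m}\prec1\quad(j\ge1).
\end{equation}
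For $Pu_0$, expand the symbol of $P_t$ in the Fourier series of $x_0$. For $G_>\eta$, use~\eqref{eq:LLT}, the expansion of the $e_a$, and the Euler-Maclaurin formula, whose only boundary terms are at time $0$.

Each term of order $j\ge1$ is of one of two kinds. It may be an integral over bounded times, where the kernels are bounded in $L^1(dx)$. Otherwise it involves some $G_i$ with $i\ge1$, whose norm in $L^1(dx)$ is $O(1/t)$. As $|\eta_a|\le2R$, these terms and their derivatives are $\prec1$. The bound $O(1/t)$ also applies to all derivatives of $G_0$, except those of first order in space. The first spatial derivatives of $\bar u_0$ are bounded by interpolation, using $|\bar u_0|\le2M$. This proves~\eqref{eq:ubar}. Note that the estimate of $\bar u-\bar u_0$ only uses $\max|\eta_a|\le2R$.

\subsubsection*{Existence of an expansion}

In the diagrams for $I_h$, write out $J=K-KQ$, $b=\bar u+K\eta$ and $\sC=K(1-\Pi)K^*$, and regard each new integration variable as a vertex. Insert the expansions of $\bar u$, of the $e_a$ and of the test functions. We take them to an order high enough to compensate the crude bound $G^h\le h^{-3}$.

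In this way $I_h$ becomes a sum of terms $S_h(\Theta)$ as in Lemma~\ref{lem:lattice}, multiplied by integer powers of $h$ and by polynomials in $\log h$ and $\log\lambda$. Indeed, each $\Theta$ is supported in a box of side $CR^2$. This box meets at most one of the hyperplanes $t=0$, $t=\tau_i$, which can be moved to $t=0$ by a lattice translation. Moreover $\|\Theta\|_{\mathcal C^m}\prec M^{3n}$, because there are at most $3n$ factors coming from $\bar u$.

A dilation by $CR^2$ brings the box to unit size, at the cost of a power of $R$ which depends only on $k$. Lemma~\ref{lem:lattice} then gives~\eqref{eq:local}, with possible additional terms $h^j(\log h)^l$ where $j<0$, or $j=0$ and $l\ge1$. It remains to prove that, for fixed $L$ and $\eta$, $I_h$ has a limit as $h\to0$ which does not depend on $\kappa$.

\subsubsection*{Cancellation of the divergences}

In this last step the constants may depend on $L$, and factors $|\log h|^C$ are omitted from error terms. A variable $\langle\xi',\psi\rangle$ is paired either with another one, which gives a convergent Riemann sum, or with a slot. In the second case it gives the bounded function $K(1-\Pi)\psi$, which is treated like $b$.

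Two sunsets have no vertex in common. Contracting a sunset gives a vertex of type $(2,1)$. Conversely, such a vertex can be replaced by a sunset in $3\times6=18$ ways, by choosing the slot of the child and then the pairing. We group the diagrams accordingly. In the diagrams without sunsets, each vertex of type $(2,1)$ then becomes a pair of points $(z,z')$ carrying the kernel
\begin{equation}\label{eq:insertion}
18B_2\,J(z,z')\sC(z,z')^2+\alpha_{2,1}\delta(z-z').
\end{equation}
By~\eqref{eq:constants} and~\eqref{eq:alpha},
\begin{equation}\label{eq:counterterm}
\alpha_{2,1}=B_0+\frac{3\log\lambda}{32\pi^2}B_2-18B_2\int_{t\le1}G^h(C^h)^2dz+O(h).
\end{equation}
Let $1>\rho_0>\rho_1>\rho_2>h$. We modify the integrals in four steps. The errors are estimated separately for the two terms of~\eqref{eq:insertion}.

(i) Insert smooth cutoffs which keep every point at time distance at least $\rho_0^2$ from $0$ and from the $\tau_i$. The error is $O(\rho_0)$, as one sees by taking the offending vertex as the root of the spanning tree. The loops are now $O(\rho_0^{-1})$, and their slots can be counted like those occupied by $b$.

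(ii) Discard the diagrams with a vertex such that $\omega(n_v,p_v)\ge1$. At every scale the cluster of this vertex has $\omega(B)\ge1$, so that the error is $O(h\rho_0^{-C})$ by~\eqref{eq:Hepp}. Only vertices of type $(1,3)$ and kernels~\eqref{eq:insertion} remain.

(iii) Insert smooth cutoffs which keep any two points at distance at least $\rho_1$, unless they belong to the same kernel~\eqref{eq:insertion}. In the region removed, at every scale above $2\rho_1$, some cluster with at least two vertices is not a sunset. The error is thus $O(\rho_1\rho_0^{-C})$. By~\eqref{eq:LLT} and comparison of sums with integrals, every factor other than~\eqref{eq:insertion} is now within $O(h^{1/2}\rho_1^{-C})$ of its continuum counterpart. We replace it by this counterpart, which is independent of $\kappa$ and has Lipschitz constant $O(\rho_1^{-C})$.

(iv) Let $\chi$ be a smooth cutoff equal to $1$ near the origin. Consider the part of the first term of~\eqref{eq:insertion} localized by $\chi((z-z')/\rho_2)$. There, $J-G^h=O(1)$ and $\sC-C^h=O(\rho_0^{-1})$. We may therefore replace $J\sC^2$ by $G^h(C^h)^2$, and $z'$ by $z$ in the other factors, with an error $O(\rho_2\rho_1^{-C})$. By~\eqref{eq:counterterm}, the coefficient of $\delta(z-z')$ becomes
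\[
B_0+\frac{3\log\lambda}{32\pi^2}B_2+18B_2\int\bigl(\chi(z/\rho_2)-\one_{t\le1}\bigr)G^h(C^h)^2dz+O(h).
\]

All kernels are now evaluated at distances at least $c\rho_2$. We replace them by their continuum counterparts, and the sums by integrals. This gives
\[
I_h=I(\rho_0,\rho_1,\rho_2)+O\bigl(\rho_0+\rho_1\rho_0^{-C}+\rho_2\rho_1^{-C}+h^{1/2}\rho_2^{-C}\bigr),
\]
where $I(\rho_0,\rho_1,\rho_2)$ depends neither on $h$ nor on $\kappa$. Choose the $\rho_i$ as powers of $h$ such that the error is $O(h^c)$, with $c>0$. The same choice can be used for all mesh sizes in $[h/2,h]$ and for two different values of $\kappa$. Hence $I_h$ converges, and its limit is independent of $\kappa$. \qed

\subsection{Proof of Lemma~\ref{lem:lattice}}\label{sec:lattice}

Expandability is a local property, because the coefficients are unique, and it is preserved by tensor products. We argue by induction on the number of vertices. For a given number, we first treat the unrestricted case, in which $H_v=\R$ for all $v$.

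Fix a vertex, denoted by $1$. Let $y=z_1$ in the unrestricted case and $y=(0,x_1)$ otherwise, and let $w=(z_v-y)_v$. Then $S_h$ is the tensor product of a Riemann sum in $y$ and of a measure $S'_h$ in $w$. By Poisson summation, the Riemann sum equals the integral to all orders in $h$, uniformly under translations. Therefore $S_h$ is expandable above an open set of values of $w$ if and only if $S'_h$ is expandable on this set.

Consider a configuration with $w\ne0$. If all the $z_v$ coincide, we are in the restricted case and their common time is not $0$. Near this configuration, $S_h$ is either zero or equal to the unrestricted integral. Otherwise, split the vertices according to whether $z_v=z_1$ or not. By~\eqref{eq:LLT}, the edges between the two groups have expansions with smooth coefficients near the configuration. Their remainders are harmless, because $G^h\le h^{-3}$. What is left is a tensor product of two smaller graphs. In both cases the induction applies, so that $S'_h$ is expandable on $\{w\ne0\}$.

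To reach the origin, set $\Theta_\rho(w)=\Theta(\rho w)$. By scaling, $S'_h(\Theta_{1/\rho})=\rho^{\mathfrak d}S'_{h/\rho}(\Theta)$ for some $\mathfrak d\in\Z$. Let $\chi$ be a cutoff equal to $1$ near $0$. We have $\chi(w)=\chi(w/h)+\int_h^1\tilde\chi(w/\rho)\frac{d\rho}{\rho}$, where $\tilde\chi$ is supported in an annulus. Hence
\begin{equation}\label{eq:EG}
S'_h(\chi\Theta)=h^{\mathfrak d}S'_1(\chi\Theta_h)+\int_h^1\rho^{\mathfrak d}S'_{h/\rho}(\tilde\chi\Theta_\rho)\frac{d\rho}{\rho}.
\end{equation}
Insert the expansion of $S'_{h/\rho}$ on the annulus, to order $N\ge\mathfrak d$. By Taylor's formula, it suffices to consider two cases.

Assume first that $\Theta$ vanishes at $0$ to parabolic order $N+1-\mathfrak d$. Then $\rho^{\mathfrak d}\tilde\chi\Theta_\rho$ is $O(\rho^{N+1})$ in $\mathcal C^m$. The first term in~\eqref{eq:EG} is $O(h^{N+1})$, and the remainder of the expansion contributes $O(h^{N+1/2})$. In the other terms, the integral may be extended to $(0,1)$ with an error $O(h^{N+1/2})$. They then have the required form.

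Assume now that $\Theta$ is a monomial of parabolic degree $i-\mathfrak d$, with $i\le N$. Then~\eqref{eq:EG} equals
\[
h^i\Bigl(S'_1(\chi\Theta)+\int_h^1\rho^{-i}S'_\rho(\tilde\chi\Theta)\frac{d\rho}{\rho}\Bigr).
\]
The terms $\rho^{j-i}(\log\rho)^l$ are integrated explicitly. The integral of the remainder is a constant plus $O(h^{N+1/2-i})$. This again has the required form. \qed

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

Condition~\eqref{eq:window} is assumed throughout this section. Section~\ref{sec:proof1} introduces an auxiliary process and three lemmas about it. The theorem is deduced in Section~\ref{sec:proof2}, and the lemmas are proved in Section~\ref{sec:proof3}.

\subsection{An auxiliary process}\label{sec:proof1}

Let $\tilde Z_a=Z_a\one_{|Z_a|\le\lambda^{1/2}}$. We now make $\eta$ random, by solving
\begin{equation}\label{eq:eta}
\eta_a=\zeta_a+\tilde Z_a(\eta,\xi').
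\end{equation}
Because of the delay, $Z_a$ only depends on those $\eta_{a'}$ for which $t_{a'}\le t_a-3D$. The system is therefore triangular. Denoting by $\gamma$ the standard Gaussian measure, we get, for every measurable $U\ge0$,
\begin{equation}\label{eq:Girsanov}
\E[U(\eta,\xi')]=\int\E_0\bigl[Ue^V\bigr]\gamma(d\eta),\qquad V=\sum_a\Bigl(\eta_a\tilde Z_a-\frac12\tilde Z_a^2\Bigr).
\end{equation}

Assume that $\max|\eta_a|\le2R$, and that $U$ depends on $\xi'$ only in a box of side $CR^2$. The terms of $V$ which are far from this box are jointly independent of $U$ under $\E_0$. The sum of the other terms is $\prec\lambda^{1/2}$ in absolute value. Removing them from both expectations in $\E_0[Ue^V]/\E_0[e^V]$, we obtain
\begin{equation}\label{eq:tilt}
\E[U\mid\eta]\le2\,\E_0[U].
\end{equation}
This allows us to apply Proposition~\ref{prop:moments} when $\eta$ is random.

The auxiliary process is
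\[
u=Pu_0+G(\xi+F),\qquad F=F(\eta,\xi').
\]

\begin{lemma}\label{lem:apriori}
With overwhelming probability, $\eta\in\cG$ and $\tilde Z_a=Z_a$ for all $a$.
\end{lemma}

\begin{lemma}\label{lem:absorb}
On the time interval $[0,\tau]$, the laws of $u$ and of the solution of~\eqref{eq:rescaled} are at total variation distance $O(\eps^k)$.
\end{lemma}

Let $g_i(t)=\lambda^{5/2}\one_{t<\tau_i}P_{\tau_i-t}\bigl(f_i(\lambda\,\cdot)\bigr)$. After rescaling, the $i$-th observation of $u$ is $y_i+\langle\xi+F,g_i\rangle$, where $y_i$ is the deterministic contribution of $x_0$. On the event of Lemma~\ref{lem:apriori} we have $\eta=\zeta+QF$, so that this observation equals
\begin{equation}\label{eq:Yhat}
\hat Y_i=y_i+\langle\eta,g_i\rangle+\langle\xi'+(1-Q)F,g_i\rangle.
\end{equation}
Thus $\nu^\eps$ is at distance $O(\eps^k)$ from the law of $\hat Y$.

\begin{lemma}\label{lem:smooth}
There exists a function $\mathfrak p\ge0$ such that $\|\partial^\alpha\mathfrak p\|_{L^1}\le C_\alpha L^{8|\alpha|/5}$ for all $\alpha$, and such that the law of $\hat Y$ is at total variation distance $O(\eps^k)$ from $\mathfrak p(y)dy$.
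\end{lemma}

\subsection{Expansion of the error}\label{sec:proof2}

\subsection*{Treatment of the characteristic function}

Let $\vartheta\in\R^q$ satisfy $|\vartheta|\le2L^{9/5}$, and let $g=\sum_i\vartheta_ig_i$. Then $|g|\le CL^{-7/10}$. Let $(\chi_c)$ be a smooth partition of unity made of the integer translates of a fixed function. Expanding the symbol of $P_t$ shows that the functions $L^{5/2}\chi_cg_i$ are regular. Set
\[
W_c=\langle\xi'+(1-Q)F,\chi_cg\rangle,\qquad\tilde W_c=W_c\one_{|W_c|\le\lambda^{1/2}}.
\]
For $\eta\in\cG$, Proposition~\ref{prop:moments} gives
\begin{equation}\label{eq:small}
\|Z_a\|_p\prec\lambda M^3,\qquad\|W_c\|_p\prec L^{-7/10}.
\end{equation}
Hence, by~\eqref{eq:Girsanov}, \eqref{eq:tilt} and~\eqref{eq:Yhat},
\begin{equation}\label{eq:char}
\E\bigl[e^{\mathrm i\vartheta\cdot Y^\eps}\bigr]=\int_{\cG}e^{\mathrm i\vartheta\cdot y+\mathrm i\langle\eta,g\rangle}\,\E_0[e^S]\,\gamma(d\eta)+O(\eps^k),\qquad S=V+\mathrm i\sum_c\tilde W_c.
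\end{equation}

We use the following bound from~\cite[Chapter~9]{FMN}. Suppose that $N$ real random variables are bounded by $A$, and have a dependency graph whose degrees are less than $D'$. Then the cumulant of order $p$ of their sum is at most $N(2D')^{p-1}p^{p-2}A^p$ in absolute value. By polarization, the same holds for complex variables with an additional factor $C^p$.

For the sum $S$, under $\E_0$ and for $\eta\in\cG$, we have $N\le CL^5$, $D'\le CR^8$ and $A\le3R\lambda^{1/2}$. Thus $|\mathrm{cum}_p(S)|\le CL^5\,p!\,\lambda^{p/3}$. The cumulant series of $s\mapsto\E_0[e^{sS}]$ therefore converges beyond $s=1$, and
\[
\E_0[e^S]=\exp\Bigl(\sum_{p=1}^{n_0}\frac{\mathrm{cum}_p(S)}{p!}+O(\eps^k)\Bigr).
\]

Expand these cumulants by multilinearity. Only the tuples which are connected in the dependency graph contribute, and their number is $\prec L^5$. By~\eqref{eq:small}, we may replace $\tilde Z_a$ and $\tilde W_c$ by $Z_a$ and $W_c$, with an error $O(\eps^k)$. Proposition~\ref{prop:expansion} applies to the resulting moments, and $\lambda^nM^{3n}\le1$. The numbers $y_i$ and $\langle e_a,\chi_cg\rangle$ have expansions in powers of $h$, by Fourier series and the Euler-Maclaurin formula. The integrand of~\eqref{eq:char} is consequently equal to
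\[
\exp\Bigl(E_{0,0}(\eta,\vartheta)+\sum_{j=1}^{2k}\sum_{l\le C_0}h^j(\log h)^lE_{j,l}(\eta,\vartheta)+O(\eps^k)\Bigr),\qquad|E_{j,l}|\le L^6.
\]
The coefficients are independent of $h$, and $E_{0,0}$ is independent of $\kappa$.

Since $hL^6\le\eps^{9/10}$, the double sum is $o(1)$. In particular $|e^{E_{0,0}}|\le2\,\E_0[e^V]$, and~\eqref{eq:Girsanov} gives $\int_\cG|e^{E_{0,0}}|d\gamma\le2$. We may thus expand the exponential of the double sum, discard the terms of degree larger than $2k$ in $h$, and integrate. Substituting $h=L\eps$, we obtain
\begin{equation}\label{eq:char2}
\E\bigl[e^{\mathrm i\vartheta\cdot Y^\eps}\bigr]=\sum_{(j,l)\in\mathcal J}\eps^j(\log\eps)^l\phi^L_{j,l}(\vartheta)+O(\eps^k),
\end{equation}
uniformly for $|\vartheta|\le2L^{9/5}$. Here $\mathcal J$ consists of $(0,0)$ and of the pairs with $1\le j\le2k$ and $l\le C_0$. The functions $\phi^L_{j,l}$ are bounded and independent of $\eps$, and $\phi^L_{0,0}$ is independent of $\kappa$.

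\subsection*{Treatment of measurable test functions}

Let $\varrho_L$ be the function on $\R^q$ whose Fourier transform is $\theta(L^{-9/5}|\vartheta|)$. Its $L^1$ norm does not depend on $L$, and its moments of positive order vanish. As $\frac85<\frac95$, Lemma~\ref{lem:smooth} and Taylor's formula give
\[
\|\nu^\eps-\nu^\eps*\varrho_L\|_{\rm TV}=O(\eps^k).
\]
Summing the local bounds in~\eqref{eq:Yhat} shows that $|\hat Y|\le L^3$ with overwhelming probability. We may therefore restrict $\nu^\eps*\varrho_L$ to $\{|y|\le L^4\}$, with an error $O(\eps^k)$. On this set we compute its density by Fourier inversion from~\eqref{eq:char2}. The error is multiplied by at most $CL^{6q}\le C\eps^{-q}$.

We apply this with $k+q+1$ in place of $k$. We obtain finite signed measures $\nu^L_{j,l}$, with $\nu^L_{0,0}$ independent of $\kappa$, such that under~\eqref{eq:window},
\begin{equation}\label{eq:windowexp}
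\Big\|\nu^\eps-\sum_{(j,l)\in\mathcal J}\eps^j(\log\eps)^l\nu^L_{j,l}\Big\|_{\rm TV}\le C\eps^{k+1}.
\end{equation}
The finite set $\mathcal J$ now depends on $k$ and $q$. Neither $\mathcal J$ nor $C$ depends on $L$.

\subsection*{Conclusion}

Let $\eps_L=L^{-100}$. When $x=\eps/\eps_L$ belongs to $[4^{-100},2^{-100}]$, inequality~\eqref{eq:windowexp} holds for both $L$ and $2L$. The admissible values of $x$ become dense in this interval as $L\to\infty$, and the functions $x^j(\log x)^l$ are linearly independent on it. In this basis, the difference of the two expansions therefore has coefficients $O(\eps_L^{k+1})$. Returning to the variable $\eps$, we find
\[
\|\nu^{2L}_{j,l}-\nu^L_{j,l}\|_{\rm TV}\le C\eps_L^{k+1-j}|\log\eps_L|^{C}.
\]
We sum these inequalities over the powers of $2$. If $j\le k$, then $\nu^L_{j,l}$ converges to a measure $\nu_{j,l}$, with an error $O(\eps_L^{k+1-j}|\log\eps_L|^C)$. If $j>k$, then $\nu^L_{j,l}$ itself satisfies such a bound.

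Every small $\eps$ satisfies~\eqref{eq:window} for some $L$. Hence~\eqref{eq:windowexp} gives~\eqref{eq:main}, with $\nu=\nu_{0,0}$. The coefficients do not depend on $k$, by uniqueness of asymptotic expansions. The measure $\nu$ is a probability measure, and it is independent of $\kappa$. In the Allen-Cahn case, it is identified by taking $\kappa=0$ and using Section~\ref{sec:limit}. This proves Theorem~\ref{th:main}.

\subsection{Proof of Lemmas~\ref{lem:apriori},~\ref{lem:absorb} and~\ref{lem:smooth}}\label{sec:proof3}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
With overwhelming probability, $\max|\zeta_a|\le R$, and thus $\max|\eta_a|\le2R$. For $t\le\tau$, the Gaussian variable $G_>\zeta(z)$ has variance at most $C\int_1^\tau(s^{-3/2}+L^{-3})ds\le C$. On the previous event, its Lipschitz constant in time is polynomial in $1/\eps$. Hence $|G_>\zeta|\le R$ on $[0,\tau]$ with overwhelming probability.

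Let $v=Pu_0+G\tilde Z$. By~\eqref{eq:eta}, $\bar u-v=G_>\zeta-(G-G_>)\tilde Z$, and the last term is $O(R^2\lambda^{1/2})$. Therefore
\begin{equation}\label{eq:uv}
|\bar u-v|\le2R\qquad\text{on }[0,\tau].
\end{equation}
Next, apply Proposition~\ref{prop:moments}, inequality~\eqref{eq:tilt} and a union bound, noting that $|K\eta|\le CR^3$. With overwhelming probability, for every $a$ such that $|\bar u|\le3M$ up to time $\min(t_a-3D,\tau)$,
\begin{equation}\label{eq:force}
\big|Z_a+\lambda\langle\one_{t<\tau}\cN(\bar u),\psi_a\rangle\big|\le\lambda M^{5/2}.
\end{equation}
For these indices $|Z_a|\le C\lambda M^3$, so that $\tilde Z_a=Z_a$. We work on the intersection of these events, and we claim that $|v|<M$ on $[0,\tau]$.

Otherwise, let $t_*$ be the first time at which $\max_x|v|\ge M$. Let $z_*=(t_*,x_*)$ be a point where this maximum is attained, and let $\mathbf e=v(z_*)/|v(z_*)|$. Since $|\tilde Z|\le C\lambda^{1/2}$, we have $t_*\ge cML^{1/2}$ and $|v(z_*)|\le M+1$.

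Choose a lattice time $t_0=t_*-L^{1/2}+O(1)$. Near $t_*$ we have $v(t)=P_{t-t_0}v(t_0)+O(1)$. By~\eqref{eq:LLT}, the first term varies by $O(ML^{-1/4})$ over bounded distances. Together with~\eqref{eq:uv}, this gives $\bar u=M\mathbf e+O(R)$ within any bounded distance of $z_*$, before $t_*$.

Away from the initial time, $Q$ reproduces constants up to $o(1)$. Thus~\eqref{eq:force} gives
\[
\tilde Z(t_*-\kappa h^2,x_*)=-\lambda M^3\bigl(\cN(\mathbf e)+o(1)\bigr).
\]
The scalar product of this vector with $\mathbf e$ is negative, by~\eqref{eq:coercive}. On the other hand, it equals $(\partial_t-A_h)(\mathbf e\cdot v)(z_*)$, where $\partial_t$ is the backward difference quotient if $\kappa>0$. This is nonnegative, because the maximum of $\mathbf e\cdot v$ over $\{t\le t_*\}$ is attained at $z_*$. This contradiction proves the claim.

Finally, \eqref{eq:uv} and~\eqref{eq:ubar} give $\eta\in\cG$, and~\eqref{eq:force} applies to every $a$.
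\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Up to time $\tau$, the process $u$ solves~\eqref{eq:rescaled} with $\xi$ replaced by $\xi+\mathcal R$, where $\mathcal R=F-\Psi^\lambda(u)$. We show that $\mathcal R$ is adapted and small.

Let $\mathcal F_t$ be generated by the restriction of $\xi$ to $[0,t)$ and by the $\zeta_a$ with $t_a+D\le t$. The covariance between $\zeta_a$ and $\xi$ is $e_a$, so that the restriction of $\xi$ to $[t,\infty)$ is independent of $\mathcal F_t$. By~\eqref{eq:eta},
\[
U_0=Pu_0+G_>(\zeta+\tilde Z)+K(\xi+\tilde Z).
\]
The kernel $G_>$ vanishes for $t\le R^2$, and $R^2>D$. Moreover $\tilde Z_a$ is a function of $U_0$ up to time $t_a-3D$. By induction over time intervals of length $D$, the processes $U_0$, $F$, $u$ and $\mathcal R$ are adapted.

Let $\Omega_1$ be the event of Lemma~\ref{lem:apriori}, and let $\tilde u=U_0+K(1-Q)F$. On $\Omega_1$,
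\[
u-\tilde u=G_>\xi'+G_>(1-Q)F+(G-K-G_>)\bigl(\eta+\xi'+(1-Q)F\bigr).
\]
By~\eqref{eq:LLT}, the kernel $G_>$ satisfies the hypothesis of~\eqref{eq:reproduction}, up to a constant factor and a negligible error. By Proposition~\ref{prop:moments} and~\eqref{eq:tilt}, all the $L^p(\Omega)$ norms of $\one_{\Omega_1}F(z)$ are $O(h^{-C_0})$. Hence $\one_{\Omega_1}(u-\tilde u)(z)$ is negligible in every $L^p(\Omega)$.

Fix $z$ with $t<\tau$. With overwhelming probability, $|U_0(z)|\le M^2h^{-1/2}$ and $|U_n(z)|\le M^{2n+2}$ for $1\le n\le n_0$. For complex $s$ and $y$ with $|s|\le\lambda^{1/2}$ and $|y|\le5M^2h^{-1/2}$, the vector field~\eqref{eq:ODE} is bounded by $h^{-3/2}$. It moves points by at most $\kappa h^{1/2}$ during one time step. Thus $\Psi^s(y)$ is analytic in $(s,y)$ and bounded by $h^{-3/2}$, for $|y|\le4M^2h^{-1/2}$.

Now $F(z)$ is the value at $s=\lambda$ of the Taylor polynomial of degree $n_0$ of $s\mapsto\Psi^s\bigl(\sum_{n=0}^{n_0}s^nU_n(z)\bigr)$. Cauchy's inequalities, in $s$ and in $y$, give
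\[
|\mathcal R(z)|\le Ch^{-3/2}\bigl(\lambda^{n_0/2}+|u(z)-\tilde u(z)|\bigr)
\]
with overwhelming probability. On the rest of $\Omega_1$ we use the bound $|\Psi^\lambda(y)|\le Ch^{-2}(1+|y|^3)$, which follows from~\eqref{eq:coercive}. We get $\E[\one_{\Omega_1}|\mathcal R(z)|^2]\le C\eps^{6k}$. By Markov's inequality, the norm of $\mathcal R$ in $L^2(\{t<\tau\})$ is at most $\eps^k$, except with probability $O(\eps^k)$.

Stop $\mathcal R$ before its $L^2$ norm exceeds $\eps^k$. By Girsanov's theorem, or its elementary version in discrete time, the law of the sum of $\xi$ and of the stopped drift has relative entropy at most $\eps^{2k}/2$ with respect to white noise. By Pinsker's inequality, the law of $\xi+\mathcal R$ is then at distance $O(\eps^k)$ from white noise. Since the solution of~\eqref{eq:rescaled} is a measurable function of the noise, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
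Let $\sigma_i=L(1-\Pi)g_i$ and $\Gamma_{ij}=\langle\sigma_i,Lg_j\rangle$. We have $|\sigma_i|\le CL^{-3/2}$. By~\eqref{eq:reproduction}, $\sigma_i$ is negligible outside a bounded time interval around $\tau_i$. Hence $\Gamma$ is bounded.

The matrix $\Gamma$ is also bounded below. Indeed, let $|\vartheta|=1$ and $g=\sum\vartheta_ig_i$. The function $L^{5/2}\Pi g$ is uniformly Lipschitz in time. By Assumption~\ref{ass:obs}, $L^{5/2}g$ has a jump at one of the times $\tau_i$, whose squared $L^2(dx)$ norm is at least $cL^3$, and it is uniformly Lipschitz on both sides. Thus $\vartheta\cdot\Gamma\vartheta\ge L^2\|(1-\Pi)g\|_{L^2}^2\ge c$.

By Gaussian regression, $\xi'=\xi''+\sum_is_i\sigma_i$, where $s\in\R^q$ is centered Gaussian with covariance $\Gamma^{-1}$ and is independent of $\xi''$. In particular $|s|\le R$ with overwhelming probability. By~\eqref{eq:Girsanov}, the conditional density of $s$ given $(\eta,\xi'')$ is proportional to $\exp(V-\frac12s\cdot\Gamma s)$.

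Let $\psi$ be one of the functions $\psi_a$ or $L^{5/2}\chi_cg_i$. Let $A_\psi$ be the maximum of the $|\sigma_j|$ within distance $CR^2$ of its support. With $\eta$ and $\xi''$ fixed, $\langle F,\psi\rangle$ is a polynomial in $s$ of bounded degree. A shift of $s$ of size $O(1/A_\psi)$ amounts to changing $b$ by $O(R^2)$ in the relevant region. Apply Proposition~\ref{prop:moments} and~\eqref{eq:tilt} on a finite grid of such shifts, and use Lagrange interpolation. We find that, with overwhelming probability, $\eta\in\cG$ and
\begin{equation}\label{eq:shift}
\sup_{|s|\le2R}|\partial_s^\alpha\langle F,\psi\rangle|\le\lambda M^4A_\psi^{|\alpha|}\qquad\text{for all }\psi\text{ and }\alpha.
\end{equation}
This event depends only on $(\eta,\xi'')$, and we restrict to it.

The truncations in $V$ are then inactive on the ball $\{|s|\le2R\}$. The number $A_\psi$ is $O(L^{-3/2})$, and it is negligible except for $O(L^3R^2)$ functions $\psi$. Summing~\eqref{eq:shift}, we obtain on this ball
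\[
|\partial_s^\alpha V|\le L^{3/5}\quad(|\alpha|\ge1),\qquad\nabla_s(L\hat Y)=\Gamma+o(1),\qquad\partial_s^\alpha(L\hat Y)=o(1)\quad(|\alpha|\ge2).
\]
Thus $s\mapsto L\hat Y$ is a diffeomorphism from the ball onto its image, and its inverse has bounded derivatives of every order.

Multiply the conditional density of $s$ by $\theta(|s|/R)$. Its derivatives of order $n$ are then bounded by $C_nL^{3n/5}$ in $L^1$. Its image under $s\mapsto\hat Y$ has a density whose derivatives of order $n$ are bounded by $C_nL^{8n/5}$ in $L^1$. Averaging this density over $(\eta,\xi'')$ in the event~\eqref{eq:shift} gives $\mathfrak p$. The mass which has been discarded is $O(\eps^k)$.
\end{proof}

\section{Proof of Theorem~\ref{th:sharp}}\label{sec:sharp}

We compare Theorem~\ref{th:main} with a direct computation at first order in $\beta$. Let $E(\eps)=\E[\varphi(Y^\eps)]$.

\subsection*{Uniformity with respect to $\beta$}

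When $B_0=0$, the constant in~\eqref{eq:main} is uniform for $\beta\in(0,1]$. Indeed, the strict inequality in~\eqref{eq:coercive} is only used in the proof of Lemma~\ref{lem:apriori}. All the coefficients $\alpha_{n,p}$ contain a factor $\beta$, so that~\eqref{eq:force} holds with an additional factor $\beta$ on its right-hand side. The contradiction in that proof is thus obtained uniformly in $\beta$.

\subsection*{The first order term}

Let $O$ be the solution of the scheme with $\beta=0$ and zero initial condition. Its spatial mean $\bar W=\langle O,1\rangle$ is a standard Brownian motion, sampled at the lattice times, and it is independent of $O-\bar W$.

Assume that $\beta\le\eps$. Then $m_\eps$ is bounded, and the moments of $X^\eps$ on $[0,T]$ are bounded by powers of $1/\eps$. The drift $(\Phi_{\Delta t}(y)-y)/\Delta t$, or $m_\eps y-\beta y^3$ if $\kappa=0$, equals
\[
-\beta H(y)+O\bigl(\beta^2\eps^{-2}(1+|y|^5)\bigr),\qquad H(y)=y^3-3c_1\eps^{-1}y.
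\]
Iterating the mild formulation once, and using $\E[\sin\bar W(T)]=0$, we get for some absolute integer $N$
\[
E(\eps)=-\beta\int_{0\le t<T}\E\bigl[\cos\bar W(T)\,\langle H(1+O(t)),1\rangle\bigr]dt+O(\beta^2\eps^{-N}).
\]
Conditionally on $\bar W$, the expectation of $H(1+O(t,x))$ is
\[
(1+\bar W(t))^3+3(1+\bar W(t))\Bigl(-C^\eps(2t,0)-t+\sum_{n\in\Z^3\setminus\{0\}}\int_{0<s\le t}G^\eps(2s,n)ds\Bigr).
\]
By~\eqref{eq:LLT}, all the terms other than $C^\eps(2t,0)$ contribute a constant plus $O(\eps^2)$ to the time integral. Moreover $\E[\cos\bar W(T)(1+\bar W(t))]=e^{-T/2}$.

We have $C^1(2t,0)=c't^{-1/2}+O(t^{-3/2})$ at infinity, with $c'$ independent of $\kappa$. By scaling,
\[
\int_{0\le t<T}C^\eps(2t,0)dt=2c'\sqrt T+c_3(\kappa)\eps+O(\eps^2),
\]
where
\[
c_3(\kappa)=\lim_{\rho\to\infty}\Bigl(\int_{0\le t<\rho}C^1(2t,0)dt-2c'\sqrt\rho\Bigr).
\]
Summing the geometric series in Fourier variables gives
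\[
c_3(\kappa)-c_3(0)=\frac{1}{(2\pi)^3}\int_{[-\pi,\pi]^3}\Bigl[\Bigl(\frac{1+\kappa\mathfrak a}{2+\kappa\mathfrak a}\Bigr)^2-\frac14\Bigr]\frac{d\vartheta}{\mathfrak a^2}.
\]
This is strictly increasing in $\kappa$, so that $c_3$ has at most one zero. We exclude this value. We have shown that, for a constant $c''$,
\begin{equation}\label{eq:firstorder}
E(\eps)=\beta\bigl(c''+3e^{-T/2}c_3(\kappa)\eps+O(\eps^2)\bigr)+O(\beta^2\eps^{-N}).
\end{equation}

\subsection*{Conclusion}

Let $k=N+3$, and define weights by
\[
\sum_iw'_ix^i=(x-1)\prod_{j=2}^k(x-2^{-j})^{l_k+1}.
\]
This polynomial does not vanish at $x=\frac12$. For small $\beta$, choose $\eps$ such that $\eps^{N+2}$ is comparable to $\beta$. By~\eqref{eq:firstorder},
\[
\Big|\sum_iw'_iE(\eps/2^i)\Big|\ge c\,\eps^{N+3}.
\]
If $\int\varphi\,d\nu_{1,l}$ vanished for every $l$, Theorem~\ref{th:main} would bound the left-hand side by $C\eps^{N+7/2}$, uniformly in $\beta$. This is impossible when $\beta$ is small.

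Hence, for every small $\beta$, the polynomial $\sum_lx^l\int\varphi\,d\nu_{1,l}$ is not zero. Fixing such a $\beta$ and letting $\eps\to0$ in~\eqref{eq:main} proves Theorem~\ref{th:sharp}.

\end{document}
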